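\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Two passes do not route them all:\\ the shuffle-exchange conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stage of the shuffle-exchange network rotates the $n$ digits of an address, and then changes one digit under the control of all the others. The shuffle-exchange conjecture, which goes back to Bene\v{s} in 1975, asserts that $2n-1$ stages realise every permutation of the addresses. A weaker form allows two full passes through the Omega network, that is, $2n$ stages.

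We refute both forms. With binary digits, $2n-1$ stages are insufficient for every $n\geq 9$. In every radix, including binary, $2n$ stages are insufficient for every $n\geq 32$. The proofs turn a routing into a family of additive conservation laws. Each counterexample differs from a simple block permutation by a single cycle, whose length does not depend on $n$.

It follows that, for $n\geq32$, the number of Omega passes needed to realise all permutations is exactly three. We also draw consequences for reversible circuits and for the Thorp shuffle.
\end{abstract}

\section{Introduction}

A \emph{controlled} gate rewrites one register, its target, in a way that depends on the contents of the others. Every permutation of the states of $n$ registers can be computed in place by $2n-1$ such gates, if the targets sweep forth and back in the order $1,\dots,n,\dots,1$. This is the Bene\v{s} network~\cite{benes65}. This article is about what happens when the targets must go round instead, in the order $1,\dots,n,1,2,\dots$.

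That order describes the \emph{shuffle-exchange network}~\cite{stone}, whose attraction is that all its stages are wired alike. A block of $n$ stages is one \emph{pass} through the Omega network~\cite{lawrie}. For registers with $k$ states, write $d(k,n)$ for the least number of stages that realise every permutation. It is classical that $d(k,n)\geq 2n-1$. Three questions arise.
\begin{enumerate}[(i)]
\item Is going round as efficient as sweeping forth and back? The \emph{shuffle-exchange conjecture}, usually attributed to Bene\v{s}~\cite{benes75}, says that $d(k,n)=2n-1$. Most work on it concerns $k=2$.
\item Are two passes enough? Parker~\cite{parker} showed that the number of passes needed is either two or three. The conjecture would make it two.
\item What could make a permutation hard to route? Counting does not help, because $2n-1$ binary stages have more switch settings than there are permutations.
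\end{enumerate}

\begin{figure}
\centering
\fbox{\begin{minipage}{0.94\textwidth}\centering
\begin{tabular}{lll}
Order of targets & Gates & Realises all permutations of $\{0,1\}^n$?\\[.5ex]\hline\\[-1.8ex]
$1,\dots,n,\ n-1,\dots,1$ & $2n-1$ & yes~\cite{benes65}\\
$1,\dots,n,\ 1,\dots,n-1$ & $2n-1$ & no, for $n\geq9$ (Theorem~\ref{th:odd})\\
$1,\dots,n,\ 1,\dots,n$ & $2n$ & no, for $n\geq32$ (Theorem~\ref{th:even})\\
$1,\dots,n,\ 1,\dots,n,\ 1,\dots,n$ & $3n$ & yes~\cite{parker}
\end{tabular}
\end{minipage}}
\caption{Four schedules of controlled gates.}
\label{fig:schedules}
\end{figure}

We answer these questions as follows (see Figure~\ref{fig:schedules}).
\begin{enumerate}[(i)]
\item The conjecture fails for binary switches: $d(2,n)\geq 2n$ for all $n\geq9$. The smallest counterexample that we give has $512$ inputs. The same argument gives $d(k,n)\geq2n$ for all $k\geq3$ and $n\geq3$.

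The binary conjecture is true for $n=3$~\cite{rv87} and $n=4$~\cite{daishen}. A proof for all $n$ was published in~\cite{cam}, and was found to be incomplete in~\cite{bhl}. Our result shows that it cannot be repaired. The closest earlier result is due to Chojecki~\cite{chojecki}, who showed that $d(k,3)=6$ for $k\geq3$, and so refuted the conjecture for larger switches. The case $n=3$ of our bound is his, and we claim no novelty for it. To our knowledge the binary case had remained open.

\item Two passes are not enough: $d(k,n)\geq 2n+1$ for all $k\geq2$ and $n\geq32$. This is our main result. We know of no earlier lower bound above $2n$, in any radix. It determines the number of passes exactly.

The binary upper bound has been lowered from $3n$ to $3n-1$~\cite{wufeng}, to $3n-4$~\cite{vr88,linialtarsi}, and, by way of the case $n=4$, to $3n-5$. We do not improve it, and so we do not determine $d(k,n)$ itself.

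\item The obstruction is additive. Heunen, Kaarsgaard and Lemonnier~\cite{hkl} develop the idea that control \emph{is} direct sum, so that a circuit can be studied through the direct sum $\oplus$ as well as through the tensor product $\otimes$ of its wires. They use this to axiomatise control, and stages can be described in similar terms. A run of stages that leaves some digits alone is a direct sum indexed by those digits. The input and the output therefore give two decompositions of one multiset of intermediate addresses. If these nearly coincide, then almost everything cancels, and what remains is an equation between a few packets.

No theorem of~\cite{hkl} is needed. We borrow the description of routings by windows of a word, from~\cite{lawrie,linialtarsi}.
\end{enumerate}

The article is self-contained. We first recall stages and routings (in Section~\ref{sec:background}). Next we build permutations from a block structure and a cycle, and derive their conservation laws (in Section~\ref{sec:layouts}). Two choices of cycle then give the two lower bounds (in Section~\ref{sec:bounds}). We end with consequences (in Section~\ref{sec:applications}) and open questions (in Section~\ref{sec:conclusion}).

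\section{Background}
\label{sec:background}

\subsection{Stages and direct sums}

Fix $k\geq2$, and write $[k]=\{0,\dots,k-1\}$. An \emph{address} is a word in $[k]^n$. The direct sum of permutations $f_w$ of $[k]$, indexed by $w\in[k]^{n-1}$, sends the address $wa$ to $wf_w(a)$. It is the general gate that targets the last digit and is controlled by the others. The \emph{perfect shuffle} $\gamma$ sends $aw$ to $wa$. It is a symmetry of the tensor product.

\begin{definition}
A \emph{stage} is a permutation of $[k]^n$ of the form
\[
\Big(\bigoplus_{w\in[k]^{n-1}}f_w\Big)\circ\gamma\ \colon\ aw\mapsto wf_w(a).
\]
A \emph{pass} is a composite of $n$ stages. We write $d(k,n)$ for the least $r$ such that every permutation of $[k]^n$ is a composite of $r$ stages.
\end{definition}

If $r$ stages realise every permutation, then so do $r+1$: to realise $\pi$, realise $\gamma^{-1}\pi$ and append $\gamma$. Hence a single permutation that is not a composite of $r$ stages proves that $d(k,n)>r$. Some authors omit the very first shuffle, which does not affect $d(k,n)$.

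\subsection{Routings}

Let $\pi$ be a permutation of $[k]^n$. We think of each $p\in[k]^n$ as a \emph{packet}, with input address $x(p)=p$ and output address $y(p)=\pi(p)$. A \emph{window} of a word is a run of $n$ consecutive digits.

\begin{definition}
Let $r\geq n$. A \emph{routing} of $\pi$ through $r$ stages assigns to each packet $p$ a word $z(p)\in[k]^{r-n}$, in such a way that every window of the word $x(p)\,z(p)\,y(p)$, viewed as a function of $p$, is a bijection onto $[k]^n$.
\end{definition}

\begin{lemma}[\cite{lawrie,linialtarsi}]
\label{lem:routing}
For $r\geq n$, a permutation is a composite of $r$ stages if and only if it has a routing through $r$ stages.
\end{lemma}
\begin{proof}
A stage drops the first digit of an address and appends a digit. The successive addresses of a packet under $r$ stages are therefore the windows of one word of length $n+r$, which begins with $x(p)$ and ends with $y(p)$. Each window is a bijection, because stages are.

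Conversely, suppose that two consecutive windows $aw$ and $wb$ are bijections. The $k$ packets with a given $w$ take each value of $a$ once and each value of $b$ once. This defines a permutation $f_w\colon a\mapsto b$, and hence a stage that carries one window to the next.
\end{proof}

\subsection{Uniform labels}

A \emph{label} is a function $f$ from packets to a finite set. For a set $S$ of packets, let $f[S]$ be the multiset of values of $f$ on $S$. Then
\begin{equation}\label{eq:additive}
f[S\sqcup S']=f[S]+f[S'],
\end{equation}
and this addition of multisets is cancellative. Call $f$ \emph{uniform} on $S$ if all elements of its codomain occur equally often in $f[S]$. By~\eqref{eq:additive}, if $f$ is uniform on two of the sets $S$, $S'$ and $S\sqcup S'$, then it is uniform on the third.

We write the number of stages as $2n+t$, so that $z$ has $n+t$ digits.

\begin{lemma}
\label{lem:uniform}
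Let $z$ be a routing through $2n+t$ stages, and let $1\leq a\leq b\leq n+t$. The label $z_a\cdots z_b$ is uniform on
\begin{enumerate}[(a)]
\item each set of packets obtained by prescribing the last $u$ digits of $x$, if $0\leq u\leq n-b$;
\item each set of packets obtained by prescribing the first $v$ digits of $y$, if $0\leq v\leq a-t-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If some digits of a bijection onto $[k]^n$ are prescribed, then any choice of other digits is uniform. For (a), apply this to the window $x_{b+1}\cdots x_n\,z_1\cdots z_b$. For (b), apply it to the window $z_a\cdots z_{n+t}\,y_1\cdots y_{a-t-1}$.
\end{proof}

Part (a) expresses that the first $b$ stages are, up to shuffling, a direct sum indexed by $x_{b+1}\cdots x_n$. Part (b) expresses the same for the last stages and a prefix of $y$.

\section{Layouts}
\label{sec:layouts}

We want permutations for which the two decompositions in Lemma~\ref{lem:uniform} nearly coincide. We start from one that sends blocks of inputs to blocks of outputs, and disturb it by a cycle on a few packets.

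\begin{definition}[Layout]
A \emph{layout} of height $h$ consists of a set $\Omega$ of $k^h$ \emph{bins}, two bijections $\xi,\eta\colon\Omega\to[k]^h$, and a cyclic sequence $\omega_1,\dots,\omega_N$ of $N\geq2$ distinct \emph{marked} bins.

An \emph{input cell} of depth $u$ is a set of bins obtained by prescribing the last $u$ digits of $\xi$. An \emph{output cell} of depth $v$ is a set of bins obtained by prescribing the first $v$ digits of $\eta$.
\end{definition}

\begin{remark}
\label{rem:cells}
A cell of depth $u$ has $k^{h-u}$ bins, and there is no other restriction. Take any partition of $\Omega$ into sets of size $k^{h-v}$, refined by any partition into sets of size $k^{h-u}$. Numbering the parts gives a bijection $\xi$ for which these are the input cells of depths $v$ and $u$. The same goes, independently, for $\eta$ and output cells. We will therefore specify layouts by their cells.
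\end{remark}

For $n\geq h$, a layout determines a permutation $\pi$ of $[k]^n$. Put
\[
\pi\big(w\,\xi(\omega)\big)=\eta(\omega)\,w\qquad(\omega\in\Omega,\ w\in[k]^{n-h}),
\]
with the exception of the $N$ \emph{stray} packets $p_i=0^{n-h}\,\xi(\omega_i)$, for which
\[
\pi(p_i)=\eta(\omega_{i+1})\,0^{n-h}\qquad(i\bmod N).
\]
Thus $\pi$ is a permutation $(\eta\xi^{-1}\otimes\mathrm{id})\circ\gamma^{n-h}$, preceded by the direct sum of an $N$-cycle and an identity.

The \emph{source} of a packet $p$ is the bin $\omega$ such that $x(p)$ ends with $\xi(\omega)$. Its \emph{destination} is the bin $\omega'$ such that $y(p)$ begins with $\eta(\omega')$. The stray packet $p_i$ goes from $\omega_i$ to $\omega_{i+1}$, and every other packet has destination equal to its source.

For $W\subseteq\Omega$, let $S(W)$ be the set of packets with source in $W$, and $D(W)$ the set of packets with destination in $W$. Both have $|W|\,k^{n-h}$ elements. A packet \emph{leaves} $W$ if it lies in $S(W)\setminus D(W)$, and \emph{enters} $W$ if it lies in $D(W)\setminus S(W)$. Only stray packets can do either.

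\subsection{Conservation}

For the rest of this section, let $t\in\{-1,0\}$ and $n\geq 2h+t$. Suppose that the permutation of a layout of height $h$ has a routing $z$ through $2n+t$ stages. For $1\leq u,v<h$, define the \emph{left} and \emph{right} labels
\[
\lambda_v=z_{v+t+1}\cdots z_{h+t},\qquad \rho_u=z_{h+t+1}\cdots z_{n-u}.
\]
They are adjacent, so the pair $(\lambda_v,\rho_u)$ is the label $z_{v+t+1}\cdots z_{n-u}$. It has $k^{n-u-v-t}$ possible values. Since $h\leq n-(h+t)$, Lemma~\ref{lem:uniform} gives the following table.
\begin{equation}\label{eq:table}
\begin{array}{c|l|l}
\text{label}&\text{is uniform on }S(W)\text{ for }W&\text{is uniform on }D(W)\text{ for }W\\\hline
\lambda_v&\text{any set of bins}&\text{a union of output cells of depth }v\\
\rho_u&\text{a union of input cells of depth }u&\text{any set of bins}\\
(\lambda_v,\rho_u)&\text{a union of input cells of depth }u&\text{a union of output cells of depth }v
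\end{array}
\end{equation}

\begin{lemma}[Conservation]
\label{lem:conservation}
In each of the following cases, the label $f$ takes the same multiset of values on the packets that enter $W$ as on those that leave $W$.
\begin{enumerate}[(a)]
\item $f=\lambda_v$, and $W$ is a union of output cells of depth $v$.
\item $f=\rho_u$, and $W$ is a union of input cells of depth $u$.
\item $f=(\lambda_v,\rho_u)$, and $W$ is both of these.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:table}, the label $f$ is uniform on $S(W)$ and on $D(W)$. These sets have the same size, so $f[S(W)]=f[D(W)]$. Cancel $f[S(W)\cap D(W)]$ from both sides.
\end{proof}

\begin{corollary}
\label{cor:constant}
If no output cell of depth $v$ contains two marked bins, then $\lambda_v$ is constant on the stray packets. If no input cell of depth $u$ contains two marked bins, then $\rho_u$ is constant on the stray packets.
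\end{corollary}
\begin{proof}
The cell that contains $\omega_i$ is entered only by $p_{i-1}$, and left only by $p_i$.
\end{proof}

\subsection{Capacity}

Conservation forces labels to agree. To reach a contradiction, we also need a set of packets that has little room for agreement, and yet meets many cells. Such a set arises as a difference.

\begin{lemma}[Capacity]
\label{lem:capacity}
Let $E$ and $R$ be disjoint sets of bins, where $|E|=k^{h-u}$ and $R$ contains no marked bin.
\begin{enumerate}[(a)]
\item Suppose that $R$ is an output cell of depth $v$, and $E\cup R$ is a union of input cells of depth $u$. Then $(\lambda_v,\rho_u)$ takes each value exactly $k^{v+t}$ times on $S(E)$.
\item Suppose that $R$ is an input cell of depth $v$, and $E\cup R$ is a union of output cells of depth $u$. Then $(\lambda_u,\rho_v)$ takes each value exactly $k^{v+t}$ times on $D(E)$.
\end{enumerate}
\end{lemma}
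\begin{proof}
No packet enters or leaves $R$, so $S(R)=D(R)$. In case (a), the label is uniform on $S(E\cup R)$ and on $D(R)$ by~\eqref{eq:table}. It is therefore uniform on their difference $S(E)$. That set has $k^{n-u}$ elements, and there are $k^{n-u-v-t}$ values.

In case (b), the label is uniform on $D(E\cup R)$ and on $S(R)$, and hence on their difference $D(E)$. The count is the same.
\end{proof}

\section{Lower bounds}
\label{sec:bounds}

\subsection{The shuffle-exchange conjecture}

When $t=-1$, the capacity $k^{v-1}$ is smaller than the number $k^v$ of output cells of depth $v$. A cycle that visits enough of these cells already overflows it.

\begin{theorem}
\label{th:odd}
If $k=2$ and $n\geq9$, or if $k\geq3$ and $n\geq3$, then $d(k,n)\geq2n$.
\end{theorem}
\begin{proof}
Put
\[
(v,u,h,N)=\begin{cases}(2,3,5,3)&\text{if }k=2,\\(1,1,2,2)&\text{if }k\geq3.\end{cases}
\]
In both cases $n\geq2h-1$, and
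\[
k^{v-1}<N\leq k^v-1,\qquad N\leq k^{u-v}+1\leq k^u,\qquad N\leq k^{h-u}.
\]

We build a layout of height $h$. Choose $\xi$ arbitrarily, and let $L$ be the union of $k^{u-v}+1$ input cells of depth $u$. Mark one bin in each of $N$ of these cells, and order the marked bins in any way. Choose $E\subseteq L$ with $k^{h-u}$ bins, including all the marked ones. The set $R=L\setminus E$ then has $k^{h-v}$ bins. Choose $\eta$ so that $R$ is an output cell of depth $v$, and the marked bins lie in $N$ different output cells of depth $v$. This is possible because there are $k^v-1\geq N$ such cells besides $R$.

Suppose that the permutation of this layout has a routing through $2n-1$ stages, so that $t=-1$. By Corollary~\ref{cor:constant}, the label $(\lambda_v,\rho_u)$ is constant on the $N$ stray packets. They all lie in $S(E)$, where no value occurs more than $k^{v-1}$ times, by Lemma~\ref{lem:capacity}(a). This contradicts $N>k^{v-1}$.
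\end{proof}

\begin{remark}
Here is the binary example for $n=9$ in full. Let $\Omega=\{0,1\}^5$, let $\xi$ be the identity, and mark $00000$, $00001$ and $00010$. Let $E$ consist of these three bins and $01000$. Let $R$ consist of the other eight words that end with $000$, $001$ or $010$. Let $\eta$ be any bijection that sends $R$ to the words beginning with $11$, and sends the marked bins to $00000$, $01000$ and $10000$.

In a routing through $17$ stages, the three stray packets would agree on $z_2z_3z_4$, and also on $z_5z_6$. But each value of $z_2\cdots z_6$ would occur exactly twice among the $64$ packets of $S(E)$.
\end{remark}

\subsection{Two passes}

\begin{theorem}
\label{th:even}
If $k\geq2$ and $n\geq32$, or if $k\geq13$ and $n\geq10$, then $d(k,n)\geq2n+1$.
\end{theorem}

When $t=0$, the capacity equals the number of cells, and a cycle that visits each cell once no longer overflows it. We use a cycle that winds four times through two halves of the layout (see Figure~\ref{fig:cycle}). In the first half, capacity forces the four windings to have \emph{different} left labels. Conservation of the pair of labels then forces them to have the \emph{same} right label. That overflows the capacity of the second half.

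\begin{figure}
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\[
\begin{array}{c|ccc|c|ccc|c}
\xrightarrow{\ a_0\ }&\ell_{1,0}&\to\cdots\to&\ell_{g,0}&\xrightarrow{\ b_0\ }&r_{1,0}&\to\cdots\to&r_{g',0}&\xrightarrow{\ a_1\ }\\
\xrightarrow{\ a_1\ }&\ell_{1,1}&\to\cdots\to&\ell_{g,1}&\xrightarrow{\ b_1\ }&r_{1,1}&\to\cdots\to&r_{g',1}&\xrightarrow{\ a_2\ }\\
\xrightarrow{\ a_2\ }&\ell_{1,2}&\to\cdots\to&\ell_{g,2}&\xrightarrow{\ b_2\ }&r_{1,2}&\to\cdots\to&r_{g',2}&\xrightarrow{\ a_3\ }\\
\xrightarrow{\ a_3\ }&\ell_{1,3}&\to\cdots\to&\ell_{g,3}&\xrightarrow{\ b_3\ }&r_{1,3}&\to\cdots\to&r_{g',3}&\xrightarrow{\ a_0\ }
\end{array}
\]
\end{minipage}}
\caption{The cycle of marked bins; arrows are stray packets. In the first half, each row lies in a large input cell and each column in a large output cell. In the second half, these roles are exchanged.}
\label{fig:cycle}
\end{figure}

Both halves come from the following construction. Given $M$, a \emph{cell system} on a set of bins is a partition into \emph{large} cells of $M^2$ bins, refined by a partition into \emph{small} cells of $M$ bins.

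\begin{lemma}
\label{lem:half}
Let $g\geq3$ and $M\geq4g$. A set of $(g+1)M^2$ bins admits two cell systems $\mathcal A$ and $\mathcal B$, distinct marked bins $\ell_{i,s}$ for $1\leq i\leq g$ and $s\in\mathbb Z/4$, and a subset $E$ of $M$ bins, with these properties.
\begin{enumerate}[(a)]
\item No small cell of either system contains two marked bins.
\item Two marked bins share a large cell of $\mathcal A$ exactly when they are in the same \emph{row}, meaning that they have the same $s$. They share a large cell of $\mathcal B$ exactly when they are in the same \emph{column}, meaning that they have the same $i$.
\item The set $E$ contains all the marked bins. There is a large cell $R$ of $\mathcal B$, disjoint from $E$, such that $E\cup R$ is a union of small cells of $\mathcal A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\mathcal A$ arbitrarily. It has $g+1\geq4$ large cells, each made of $M\geq g$ small cells. For each $s$ take a different large cell, and mark bins $\ell_{1,s},\dots,\ell_{g,s}$ in $g$ different small cells inside it.

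Let $L$ be a union of $M+1$ small cells of $\mathcal A$, including the $4g\leq M$ that contain marked bins. Choose $E\subseteq L$ with $M$ bins, including all the marked ones. Then $R=L\setminus E$ has $M^2$ bins, and none is marked.

Make $R$ a large cell of $\mathcal B$. Divide the other $gM^2$ bins into $g$ large cells, with column $i$ in the $i$th. Finally, divide each large cell of $\mathcal B$ into $M\geq4$ small cells, putting its marked bins into different ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:even}]
If $n\geq32$, put $(v,\mu)=(4,6)$. Otherwise $k\geq13$, and we put $(v,\mu)=(1,2)$. Let
\[
V=k^v,\qquad M=k^\mu,\qquad u=v+\mu,\qquad h=v+2\mu.
\]
In both cases $V\geq13$, $M\geq2V+4$ and $n\geq2h$. Let $g=\lfloor V/2\rfloor+1$ and $g'=\lceil V/2\rceil-3$. Then $4\leq g'\leq g$ and $4g\leq M$, and
\begin{equation}\label{eq:counts}
(g+1)+(g'+1)=V,\qquad 2g>V,\qquad 4g'\geq2V-12>V.
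\end{equation}

\emph{The layout.} Let $\Omega=\Omega_1\sqcup\Omega_2$, with $(g+1)M^2$ bins in $\Omega_1$ and $(g'+1)M^2$ bins in $\Omega_2$. The total is $VM^2=k^h$. Apply Lemma~\ref{lem:half} to each half.
\begin{itemize}
\item On $\Omega_1$, use $\mathcal A$ as input cells and $\mathcal B$ as output cells. Call the marked bins $\ell_{i,s}$, and the distinguished subset $E_1$.
\item On $\Omega_2$, with $g'$ in place of $g$, use $\mathcal A$ as output cells and $\mathcal B$ as input cells. Call the marked bins $r_{i,s}$, and the distinguished subset $E_2$.
\end{itemize}
By Remark~\ref{rem:cells} there are $\xi$ and $\eta$ with these cells, the large ones having depth $v$ and the small ones depth $u$. Order the marked bins as in Figure~\ref{fig:cycle}: for $s=0,1,2,3$ in turn, list $\ell_{1,s},\dots,\ell_{g,s},r_{1,s},\dots,r_{g',s}$. Let $a_s$ be the stray packet from $r_{g',s-1}$ to $\ell_{1,s}$, and let $b_s$ be the stray packet from $\ell_{g,s}$ to $r_{1,s}$.

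Suppose that the permutation of this layout has a routing through $2n$ stages, so that $t=0$. Abbreviate $\lambda=\lambda_v$ and $\rho=\rho_v$.

\emph{Step 1: two capacity bounds.} By Lemma~\ref{lem:half}(a) and Corollary~\ref{cor:constant}, both $\lambda_u$ and $\rho_u$ are constant on the stray packets. By Lemma~\ref{lem:half}(c), part (a) of Lemma~\ref{lem:capacity} applies to $E_1$, and part (b) applies to $E_2$. Hence:
\begin{align}
&\text{at most $V$ stray packets with source in $\Omega_1$ have the same value of $\lambda$;}\label{eq:cap1}\\
&\text{at most $V$ stray packets with destination in $\Omega_2$ have the same value of $\rho$.}\label{eq:cap2}
\end{align}

\emph{Step 2: rows.} The large input cell that contains row $s$ of $\Omega_1$ is entered only by $a_s$, and left only by $b_s$. The large output cell that contains row $s$ of $\Omega_2$ is entered only by $b_s$, and left only by $a_{s+1}$. Parts (b) and (a) of Lemma~\ref{lem:conservation} give
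\begin{equation}\label{eq:rows}
\rho(a_s)=\rho(b_s),\qquad\lambda(b_s)=\lambda(a_{s+1})\qquad(s\in\mathbb Z/4).
\end{equation}

\emph{Step 3: the four values $\lambda(a_s)$ are distinct.} The large output cell that contains column $i$ of $\Omega_1$ is entered by four packets and left by four. Those that enter are the $a_s$ if $i=1$, and otherwise they are the four that leave column $i-1$. Apply Lemma~\ref{lem:conservation}(a) for $i=1,\dots,g$ in turn. It shows that, on the four packets that leave any column, $\lambda$ takes the same multiset of values as on $a_0,\dots,a_3$. If this multiset had a repeated value, that value would occur on at least $2g$ stray packets with source in $\Omega_1$. As $2g>V$, this would contradict~\eqref{eq:cap1}.

\emph{Step 4: the four values $\rho(b_s)$ are equal.} The set $\Omega_1$ is a union of large input cells, and also a union of large output cells. The packets that enter it are the $a_s$, and those that leave it are the $b_s$. By Lemma~\ref{lem:conservation}(c), each pair $(\lambda(b_s),\rho(b_s))$ therefore equals $(\lambda(a_j),\rho(a_j))$ for some $j$. By~\eqref{eq:rows} and Step~3, the first coordinate forces $j=s+1$. The second coordinate and~\eqref{eq:rows} then give
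\[
\rho(b_s)=\rho(a_{s+1})=\rho(b_{s+1}).
\]

\emph{Step 5: overflow.} The large input cell that contains column $i$ of $\Omega_2$ is entered by four packets and left by four. Those that enter are the $b_s$ if $i=1$, and otherwise they are the four that leave column $i-1$. By Step~4 and repeated use of Lemma~\ref{lem:conservation}(b), the label $\rho$ is constant on all $4g'$ stray packets with destination in $\Omega_2$. As $4g'>V$ by~\eqref{eq:counts}, this contradicts~\eqref{eq:cap2}.

So there is no such routing. By Lemma~\ref{lem:routing}, the permutation is not a composite of $2n$ stages.
\end{proof}

For $k=2$, this proof uses $V=16$, $g=9$ and $g'=5$. The offending cycle then has $56$ packets, however large $n$ is.

\section{Applications}
\label{sec:applications}

\subsection{Passes through the Omega network}

Theorem~\ref{th:even} meets the known upper bound on the number of passes. That bound is due to Parker~\cite{parker} in the binary case (see also~\cite{wufeng,linialtarsi}). For completeness, we recall an argument that works in every radix.

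\begin{proposition}
\label{prop:three}
Every permutation of $[k]^n$ is a composite of three passes.
\end{proposition}
\begin{proof}
We first construct labels $c_1,\dots,c_n$ with values in $[k]$ such that, for $0\leq j\leq n$, both
\begin{equation}\label{eq:benes}
x_{j+1}\cdots x_n\,c_1\cdots c_j\qquad\text{and}\qquad c_1\cdots c_j\,y_1\cdots y_{n-j}
\end{equation}
are bijections. This holds for $j=0$. Given $c_1,\dots,c_{j-1}$, form the bipartite multigraph in which each packet is an edge from its value of $x_{j+1}\cdots x_n\,c_1\cdots c_{j-1}$ to its value of $c_1\cdots c_{j-1}\,y_1\cdots y_{n-j}$. This multigraph is $k$-regular, so by K\H{o}nig's theorem it has a proper edge colouring with $k$ colours. Take $c_j$ to be that colouring.

Write $i'=n+1-i$. Working modulo $k$, put $e_i=c_{i'}+c_i$ if $i<i'$, and $e_i=c_{i'}$ otherwise. We claim that $c_1\cdots c_n\,e_1\cdots e_n$ is a routing through $3n$ stages. It suffices to show that each window determines the packet. The windows that meet $x$ are covered by~\eqref{eq:benes}.

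The window $c_{j+1}\cdots c_n\,e_1\cdots e_j$ determines every $c_i$ with $i\leq j$. Indeed, if $i'>j$, then $c_i=e_i-c_{i'}$. If $i'\leq j$, then $e_i$ and $e_{i'}$ together determine $c_i$ and $c_{i'}$. Now use~\eqref{eq:benes} for the full word $c_1\cdots c_n$.

The window $e_{j+1}\cdots e_n\,y_1\cdots y_j$ contains $e_{i'}$ for every $i\leq n-j$. This digit is $c_i$, plus $c_{i'}$ when $i'<i$. So the window determines $c_1,\dots,c_{n-j}$ in turn, and~\eqref{eq:benes} applies again.
\end{proof}

\begin{corollary}
For $k\geq2$ and $n\geq32$, the least number of passes through the Omega network that realise every permutation of $[k]^n$ is exactly three.
\end{corollary}

\subsection{Reversible circuits}

Move all the shuffles in a composite of $r$ stages to the end. What remains is a circuit of $r$ controlled gates with targets $1,\dots,n,1,2,\dots$, followed by a fixed rotation of the wires. Every such circuit arises in this way. For $r=2n$ the rotation is the identity.

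\begin{corollary}
For $n\geq32$, some reversible Boolean function of $n$ bits is computed by no ancilla-free circuit of the following shape: for $i=1,\dots,n$ in turn, apply any number of multiply controlled NOT gates with target $i$, and then make a second such sweep in the same order.
\end{corollary}
\begin{proof}
Consecutive gates with the same target compose to one controlled gate. Such a circuit is therefore a composite of two passes, and Theorem~\ref{th:even} applies.
\end{proof}

If the second sweep runs in the opposite order, then every reversible function can be computed~\cite{benes65}. The direction of the second sweep thus decides universality.

\subsection{The Thorp shuffle}

In the Thorp shuffle~\cite{thorp}, a deck of $2^n$ cards is cut into two equal piles. Cards at the same height in the two piles are paired, and the pairs are stacked in order, with a fair coin deciding the order within each pair. This is a uniformly random binary stage.

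\begin{corollary}
For $n\geq32$ and $r\leq2n$, some ordering of the deck has probability zero after $r$ Thorp shuffles. In particular, the separation distance from the uniform distribution is still $1$ after $2n$ shuffles.
\end{corollary}

\section{Conclusion}
\label{sec:conclusion}

The number of passes is now known for large $n$, but the number of stages is not. Several questions remain.
\begin{itemize}
\item For $n\geq32$ we have $2n+1\leq d(2,n)\leq3n-5$. Is $d(2,n)-2n$ bounded? Our argument stops at $2n$ stages. One more stage multiplies the capacity by $k$, and then Step~3 no longer separates the windings.

\item The binary conjecture holds for $n\leq4$ and fails for $n\geq9$. What happens for $5\leq n\leq8$? What is the least $n$ for which two passes fail?

\item Our counterexamples rely on cells that very few packets enter or leave. Do $2n-1$ stages realise almost all permutations?

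\item Lemma~\ref{lem:uniform} has an analogue for every order of targets. Which orders are universal?

\item How hard is it to decide whether a given permutation can be routed in two passes?
\end{itemize}

\end{document}
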